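# The Eighth Moment in the Invariant Theory of Compact Groups

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Let $\chi$ be a character of a compact Lie group, finite or not. We prove that a bound on $\int|\chi|^8$ implies a bound $\int|\chi|^{2k}\le C^{k^2}$ for all $k$, with $C$ independent of the group and of the dimension, and we describe the representations which satisfy such bounds. Neither $8$ nor $k^2$ can be improved. It follows that every limit of Sato–Tate functions grows at one of three rates. It also follows that a representation whose invariants agree in low degree with those of an irreducible representation of a connected group is irreducible under the identity component, where "low" depends only on the fourth moment.

## 0. Introduction

Let $V$ be a finite-dimensional complex representation of a compact Lie group $G$, with character $\chi$. The law of $\chi(g)$ for a Haar-random $g$ is the **Sato–Tate measure** of $(G,V)$. Its moments make up the **Sato–Tate function**
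$$F_{G,V}(a,b)=\int_G\chi^a\bar\chi^b=\dim\,(V^{\otimes a}\otimes V^{*\otimes b})^G,$$
and we write $M_{2k}(G,V)=F_{G,V}(k,k)=\dim\operatorname{End}_G(V^{\otimes k})$. What do the first few of these integers reveal when nothing is known about $\dim V$?

Larsen [14] gave a criterion for a Sato–Tate function to be determined by finitely many of its values. It applies when $G$ is connected and semisimple and $V$ is irreducible. His argument first recovers $\dim V$ and then works inside $U(V)$, so the number of values needed grows with the dimension. It does not address limits in which $\dim V\to\infty$, such as the Gaussian limits of [3]. Dimension-free statements are known when the moments are as small as possible. The first is Larsen's alternative [10]. The second is his eighth moment conjecture, proved by Guralnick and Tiep [6]: in dimension greater than $6$, a closed subgroup of a unitary, orthogonal or symplectic group with the same eighth moment as the ambient group contains its derived group.

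This paper treats arbitrary values of the eighth moment. The main result, Theorem 4.3, shows that for every $M$ there is a constant $C$ such that, for all $G$ and $V$,
$$M_8(G,V)\le M\quad\Longrightarrow\quad M_{2k}(G,V)\le C^{k^2}\ \text{ for all }k. \tag{0.1}$$
It also gives a necessary and sufficient structural condition for $M_8$ to be bounded. The sixth moment suffices in (0.1) if $V$ is primitive, and the fourth if $G$ is connected. The numbers $8$, $6$, $4$ and the exponent $k^2$ are all best possible.

We draw two consequences about limits. Theorem 5.1 says that a limit $F$ of Sato–Tate functions either is a Sato–Tate function, or has $\log F(k,k)$ of exact order $k\log k$ or $k^2$. Theorem 6.3 is an analogue of Larsen's conjecture for an arbitrary irreducible representation $V$ of a connected group $G$. Any pair $(G',V')$ whose dimension data, in the sense of [15], match those of $(G,V)$ up to a degree depending only on $M_4(G,V)$ has $V'$ irreducible under $G'^\circ$. No inclusion between the groups is assumed.

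For permutation representations, moments count orbits on tuples. In that case the boundedness of the higher moments belongs to the theory of finite structures with few $4$-types of Cherlin and Hrushovski [1], which builds on work of Kantor, Liebeck and Macpherson [9]. Powers of characters of low level have been estimated for finite classical groups by Guralnick, Larsen and Tiep [4], [5], and for symmetric groups by Lifshitz and Marmor [18]. We use results from [4] and [5], as well as the classification of finite simple groups.

The interest of dimension-free results comes largely from monodromy. The $2k$th moment of the geometric monodromy group of a pure $\ell$-adic sheaf is read off from averages of $2k$-fold character sums. In practice only a few of these can be estimated, while the rank of the sheaf is unbounded in the families one studies [10]. By (0.1), a bound for the eighth moment bounds all the others, whatever the monodromy group may be. The theorem also decides when a sequence of complex representations can be interpolated in the sense of Deligne [2]; see Corollary 4.5.

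Several familiar quantities have moments which stay bounded as the dimension grows: the trace of a random unitary matrix, the number of fixed points of a random permutation, and the number of fixed vectors of a random invertible matrix over a fixed finite field. Weil representations supply square roots of the last. Sums and tensor products preserve boundedness, and Hölder's inequality shows that induction does too, provided the underlying permutation representation has bounded moments. This lets us treat the layers of an imprimitive group separately, without knowing how they interact. We show that these constructions account for all examples.

Section 1 collects the inequalities for sums, products and induction. Section 2 deals with simple groups and Section 3 with permutation groups. The main theorem is proved in Section 4, and the last two sections contain the applications to limits.

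## 1. Some moment inequalities

A **pair** $(G,V)$ consists of a compact Lie group, possibly finite, and a non-zero finite-dimensional unitary representation, not necessarily faithful. We also use projective representations, for which $|\chi|$, the $G$-module $\operatorname{End}V$ and the numbers $M_{2k}$ are still defined. For even $t\ge2$ put
$$\|V\|_t=M_t(G,V)^{1/t}=\Bigl(\int_G|\chi|^t\Bigr)^{1/t}.$$
This is at least $1$ and is non-decreasing in $t$.

Our statements concern families of pairs. **Bounded** means bounded over the family, and **large** means greater than a suitable bounded quantity. Implied constants, and constants named $c$, are bounded. The integer $M$ is a bound for whichever moment or number of orbits is assumed bounded. Taking the family of all pairs which satisfy a given hypothesis, one obtains constants depending only on $M$.

Passing to a subrepresentation cannot increase $M_{2k}$. The number of irreducible summands is at most $M_2$ for $V$ and at most $M_4$ for $\operatorname{End}V$. In particular $M_4\ge2$ if $\dim V>1$. If $H$ is open in $G$, then
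$$M_{2k}(G,V)\le M_{2k}(H,V)\le[G:H]\,M_{2k}(G,V).$$

**Lemma 1.1:** *(a) For projective representations $V,W$ of $G$,*
$$M_{2k}(V)M_{2k}(W)\le M_{2k}(V\otimes W),\qquad \|V\otimes W\|_t\le\|V\|_{2t}\|W\|_{2t}.$$

*(b) Let $V=\operatorname{Ind}_H^GW$ with $H$ open, and let $X=G/H$. Then $M_{2k}(H,W)$ and the number of $G$-orbits on $X^k$ are both at most $M_{2k}(G,V)$, and*
$$\|V\|_t\le\|\mathbb C[X]\|_{2t}\,\|W\|_{2t}.$$

*Proof:* In (a), the tensor product of the two algebras of invariant endomorphisms embeds in $\operatorname{End}_G((V\otimes W)^{\otimes k})$. The second inequality is Cauchy–Schwarz.

In (b), write $V=\bigoplus_{x\in X}W_x$. Then $V^{\otimes k}$ is a direct sum of non-zero subrepresentations indexed by the orbits on $X^k$, and the diagonal contributes $\operatorname{Ind}_H^G(W^{\otimes k})$. This gives the first two bounds. Let $\pi$ and $\psi$ be the characters of $\mathbb C[X]$ and $W$. Since $\chi(g)$ is a sum of $\pi(g)$ values of $\psi$, we have $|\chi|^t\le\pi^{t-1}\operatorname{Ind}_H^G|\psi|^t$. By Frobenius reciprocity,
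$$\int_G|\chi|^t\le\int_H\pi^{t-1}|\psi|^t\le\Bigl(\int_H\pi^{2t-2}\Bigr)^{1/2}\|W\|_{2t}^t .$$
Finally, $\int_H\pi^{2t-2}=\int_G\pi^{2t-1}\le\int_G\pi^{2t}$. ∎

For representations of possibly different groups, write $W\preceq V$ if
$$\|W\|_t\le c\,\|V\|_{ct}^{\,c}\quad\text{for all even }t,$$
with $c$ a bounded positive integer. We extend this to finite sets $\mathcal W$ of pairs by putting $\|\mathcal W\|_t=\max_{W\in\mathcal W}\|W\|_t$. We write $\sim$ when $\preceq$ holds in both directions. These relations may be composed a bounded number of times. The inequalities above, with the triangle inequality, give the following.

**Corollary 1.2:** *A direct sum or tensor product of boundedly many representations is $\sim$ the set of its terms. The restriction of $V$ to a subgroup of bounded index is $\sim V$. Moreover $\operatorname{Ind}_H^GW\sim\{W,\mathbb C[G/H]\}$.* ∎

A **finite classical group** will mean $S=SL(U)$, $SU(U)$, $Sp(U)$ or $\Omega(U)$, where $U$ is a space of dimension at least $9$ over a finite field. In the last three cases the Hermitian or bilinear form is non-degenerate. The papers [4] and [5] attach to $S$ an explicit character $\omega$ of Weil type, which satisfies $|\omega(g)|\le2|U^g|$. The **level** of an irreducible character is the least $j$ such that it occurs in $\omega^j$.

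We call the pairs $(S,W)$ of a family **elementary** if each has one of the following types.

* **I.** $\dim W$ is bounded.
* **II.** $S$ is $SU(n)$, $SO(n)$ or $USp(n)$, and $W$ is an irreducible constituent of $(\mathbb C^n)^{\otimes a}\otimes(\mathbb C^n)^{*\otimes b}$ with $a+b$ bounded.
* **III.** $S=A_n$, and $W$ is an irreducible constituent of $(\mathbb C^n)^{\otimes j}$ with $j$ bounded.
* **IV.** $S$ is a finite classical group over a field of bounded order, and $W$ is $\mathbb C[U]$ or a non-trivial irreducible representation of bounded level.

The pairs of a family are **tame** if each is $\sim$ a set of boundedly many elementary pairs.

**Lemma 1.3:** *In types I–III, $\|W\|_t\le t^c$. In type IV, $\|W\|_t\le c^t$, and there is an $\varepsilon>0$, depending only on the family, such that $\|W\|_t\ge2^{\varepsilon t}$ for $1/\varepsilon\le t\le\dim U$.*

*Proof:* In types II and III we have $M_t(S,\mathbb C^n)\le2t^t$, by classical invariant theory [21] and by counting set partitions respectively. The first assertion follows.

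In type IV, let $q$ be the order of the field of scalars of $U$. By Witt's theorem, the orbit of a $k$-tuple under the full isometry group (or $GL(U)$) is determined by its linear relations and the values of the form. There are at most $q^{k^2}$ possibilities for each, and $S$ has index at most $q^2$ in that group. Hence
$$\int_S|U^g|^k\le q^{4k^2}, \tag{1.1}$$
which gives the upper bound.

For the lower bound, put $k=\lfloor t/4\rfloor$ and $j=\lfloor k/(256\log_2q)\rfloor$. We may assume $j\ge8$. Write $U=U'\oplus U''$ with $\dim U'=2j$. If there is a form, take the sum orthogonal and $U'$ hyperbolic. Then $S$ contains a copy of $SL_j(p)$ which preserves $U'$ and is trivial on $U''$, where $p$ is the characteristic. It acts faithfully on $W$, because the kernel of $S$ on $W$ is central. The non-trivial characters of its unipotent subgroup $\mathbb F_p^{j-1}$ are permuted transitively by $SL_{j-1}(p)$, so this unipotent subgroup has at least $2^{j-2}$ eigenspaces on $W$.

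These eigenspaces are stable under the group $T$ of elements of $S$ which fix $U'$ pointwise and preserve $U''$. As $S/T$ is an orbit in $U^{2j}\times(U^*)^{2j}$, its permutation character is at most $|U^g|^{4j}$. By Cauchy–Schwarz and (1.1),
$$2^{(j-2)k}\le M_{2k}(T,W)\le\int_S|U^g|^{4j}|\chi_W(g)|^{2k}\le q^{128j^2}M_{4k}(S,W)^{1/2}.$$
Thus $M_{4k}(S,W)\ge2^{(j-4)k}$, and $\|W\|_t\ge2^{(j-4)/4}$. ∎

## 2. Simple groups with bounded fourth moment

A **simple group** will be a non-abelian finite simple group or a connected compact simple Lie group with trivial center. Its projective representations lift to its universal cover. As in [6], information about $\operatorname{End}V$ is first converted into a bound for $\dim V$.

**Lemma 2.1:** *Suppose $M_4(G,V)\le M$. If a $G$-stable subspace $L\subset\operatorname{End}V$ contains $1$ and generates $\operatorname{End}V$ as an algebra, then the products of $M$ elements of $L$ span $\operatorname{End}V$.*

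*Proof:* The $G$-modules $L\subset L^2\subset\cdots$ increase strictly until they reach $\operatorname{End}V$, which has length at most $M$. ∎

**Lemma 2.2:** *Let $\Gamma\subset PU(V)$ be a finite group with a normal simple subgroup of Lie type over $\mathbb F_q$. If $M_4(\Gamma,V)$ is bounded, then so is $q$.*

*Proof:* We may assume $q$ large. The universal cover $S$ of the simple group is then the corresponding finite group of simply connected type. Let $B=TR$ be a Borel subgroup of $S$, with torus $T$ and unipotent radical $R$. Let $Y\cong\mathbb F_q$ be the root subgroup of the highest root $\alpha$, or the center of $R$ if $S$ is a Suzuki or Ree group. Then $R$ centralizes $Y$, and $T$ acts on $Y$ through a group $\Lambda$ which is free on $Y\setminus\{1\}$ and has order at least $(q-1)/2$. Indeed, in the first case $\Lambda=\alpha(T)\subset\mathbb F_q^\times$ contains the squares, and in the second $\Lambda$ is regular on $Y\setminus\{1\}$.

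Some non-trivial character of $Y$ occurs in $V$. The projections onto the eigenspaces of its $\Lambda$-conjugates span a copy of the regular representation of $\Lambda$ in $\operatorname{End}V$. So every $\lambda\in\widehat\Lambda$, viewed as a character of $B$, occurs in $\operatorname{End}V$.

By Mackey's formula and the Bruhat decomposition, two characters of $B/R$ which occur in the same irreducible $S$-module are conjugate under the Weyl group. At most $16$ elements of $\widehat\Lambda$ lie in one Weyl orbit. For Suzuki and Ree groups this holds because the Weyl group has order at most $16$. Otherwise, if $\lambda'$ is conjugate to $\lambda$, evaluation at $\alpha^\vee(x)$ gives $\lambda'(x^2)=\lambda(x^i)$ for all $x\in\mathbb F_q^\times$ and some $|i|\le2$. This leaves at most $10$ choices for $\lambda'$.

An irreducible $\Gamma$-module restricts to a sum of $\operatorname{Aut}(S)$-conjugates of one irreducible $S$-module. Inner and diagonal automorphisms do not change which characters of $B/R$ occur, and they generate a subgroup of index at most $6\log_2q$ in $\operatorname{Aut}(S)$. Each irreducible $\Gamma$-summand of $\operatorname{End}V$ therefore accounts for at most $96\log_2q$ elements of $\widehat\Lambda$. Hence $M_4(\Gamma,V)\ge(q-1)/(192\log_2q)$. ∎

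We need two facts about complex representations of small degree. For each $a$ there is a $j$ such that the following hold once $n$, respectively $\dim U$, is large enough in terms of $a$.

* **(F1)** An irreducible projective representation of $A_n$ of dimension at most $n^a$ lifts to a constituent of $(\mathbb C^n)^{\otimes j}$. See [8], and [12] §5.3 for the double cover.
* **(F2)** An irreducible character of a finite classical group of degree at most $|U|^a$ has level at most $j$. This is immediate from the lower bounds for the degree in terms of the level, proved in [4] for $SL$ and $SU$ and in [5] for $Sp$ and $\Omega$.

**Proposition 2.3:** *An irreducible projective representation $V$ of a simple group with $M_4$ bounded lifts to an elementary representation of a central cover.*

*Proof:* Suppose first that the group is connected, with complexified Lie algebra $\mathfrak g$. Apply Lemma 2.1 to $L=\mathbb C+\mathfrak g$. If the rank $l$ is bounded, so is $\dim V$. Otherwise $\mathfrak g$ is classical. If $\lambda$ is the highest weight of $V$, the weight $\lambda+\lambda^*$ of $\operatorname{End}V$ is a sum of at most $M$ roots. Its standard coordinates thus have absolute values summing to at most $2M$.

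For $SU(n)$ these coordinates are $\lambda_i-\lambda_{n+1-i}$. Normalizing by $\lambda_{\lceil n/2\rceil}=0$ gives $\sum|\lambda_i|\le M$. In the other series, the first $l-1$ coordinates are the non-increasing integers $2\lambda_i\ge0$. For $l>2M+1$ this forces $\lambda_{l-1}=\lambda_l=0$, so the $\lambda_i$ are integers with sum at most $M$. In each case $V$ has type II.

For $A_n$, let $L$ be spanned by $1$ and lifts of the $3$-cycles. Then $(\dim V)^2\le n^{3M}$, and (F1) applies.

By Lemma 2.2 and the classification, the remaining groups have bounded order or are classical over a bounded field with $\dim U$ large. In the latter case, let $\mathcal K$ be the set of elements of the universal cover whose fixed space in $U$ has codimension at most $2$. It is a normal subset containing the long root elements, so it generates. Its span in $\operatorname{End}V$ has dimension at most $|U|^4$, whence $(\dim V)^2\le|U|^{4M}$. Now (F2) gives type IV, unless the characteristic is odd, the cover is $\operatorname{Spin}(U)$, and the element $-1$ of the Clifford algebra acts on $V$ as $-1$.

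To exclude this case, let $Q$ be the quadratic form. Suppose $x\in\operatorname{Spin}(U)$ fixes $u$ and negates $v$, where $Q(u)=Q(v)=1$. Then $uv\in\operatorname{Spin}(U)$ anticommutes with $x$, so $\chi(x)=0$. Let $g$ be a product of $4M+2$ orthonormal vectors. Its eigenspaces $U_\pm$ both have dimension at least $4M+2$. A product $h$ of $M$ elements of $\mathcal K$ fixes a subspace $U_0$ of codimension at most $2M$. The element $gh$ acts as $\pm1$ on $U_\pm\cap U_0$, and on each of these spaces $Q$ has rank at least $2$ and so represents $1$. Thus $\chi(gh)=0$. By Lemma 2.1 such elements $h$ span $\operatorname{End}V$, a contradiction. ∎

**Proposition 2.4:** *Let $\Gamma\subset PU(V)$ be closed, with $M_4(\Gamma,V)$ bounded. Suppose $\Gamma$ has a normal subgroup $N=S_1\times\cdots\times S_r$ with trivial centralizer, where $r$ is bounded and the $S_i$ are simple, all finite or all connected. Then $[\Gamma:N]$ is bounded, and under the universal cover of $N$ the space $V$ is a sum of boundedly many external tensor products of irreducible elementary representations. In particular $V$ is tame.*

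*Proof:* The subgroup which normalizes every $S_i$ has index at most $r!$. Lemma 2.2, applied to it, bounds the field of each $S_i$ of Lie type. The order of $\operatorname{Out}(S_i)$ is bounded in terms of that field, and is at most $6$ for the other simple groups. Hence $[\Gamma:N]\le r!\prod|\operatorname{Out}(S_i)|$ is bounded, and so is $M_4(N,V)$. Now apply Lemma 1.1(a), Proposition 2.3 and Corollary 1.2. ∎

## 3. Groups with few orbits

The results of this section are close to those of [9] and [1]. We give proofs because we need a hypothesis on pairs in the linear case, and two-sided estimates in general. The first lemma is the usual bound for the diameter of an orbital graph; compare [16].

**Lemma 3.1:** *Let $H$ act on a finite abelian group $A$ with at most $M$ orbits. If $\Delta$ is an $H$-stable generating subset containing $0$, then $|A|\le|\Delta|^M$.*

*Proof:* The $H$-stable sets $\Delta\subset\Delta+\Delta\subset\cdots$ increase strictly until they reach $A$. ∎

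Call a linear action of $H$ on a finite $\mathbb F_p$-space $A$ **standard** if $A$ is a direct sum of boundedly many subspaces $A_i$, permuted by $H$, each satisfying one of two conditions:

* $|A_i|$ is bounded;
* the group induced on $A_i$ by its stabilizer has a normal subgroup of bounded index which is a finite classical group over a bounded field, and $A_i$ is a sum of boundedly many copies of its natural module.

By Corollary 1.2, the pair $(H,\mathbb C[A])$ is then tame.

We quote the following facts about a non-trivial absolutely irreducible module $B$, of dimension $m$ and characteristic $p$, for a finite quasisimple group $N$ of large order.

* **(F3)** If $N$ is of Lie type in characteristic other than $p$, then $\log|N|=O(\log^2m)$. This follows from the Landazuri–Seitz bounds, [12] §5.3.
* **(F4)** If $N$ covers $A_n$ and $m\le n^{3/2}$, then $B$ is the non-trivial composition factor of the permutation module, [12] §5.3.
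* **(F5)** If $N$ is of Lie type over $\mathbb F_{p^f}$, then over $\overline{\mathbb F}_p$ there is a unique decomposition $B=\bigotimes_{i=0}^{f-1}B_i^{(p^i)}$ with the $B_i$ restricted irreducible modules for the simply connected algebraic group (with Steinberg's convention for Suzuki and Ree groups). A Sylow $p$-subgroup fixes exactly the highest weight line. See [20] and [12] §5.4.
* **(F6)** For a classical algebraic group of rank $l>11$, consider a restricted irreducible module of dimension at most $l^3/8$ other than the trivial module, the natural module and its dual. It has dimension at least $l^2/2$, and its highest weight is $\omega_2$, $2\omega_1$, or in type $A$ one of $\omega_{l-1}$, $2\omega_l$, $\omega_1+\omega_l$. See [19] Theorem 5.1. For $p=2$ we use type $C$ in place of type $B$.

**Proposition 3.2:** *If $H\subset GL(A)$ is irreducible over $\mathbb F_p$ and has boundedly many orbits on $A\times A$, then the action is standard.*

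*Proof:* Choose a decomposition $A=A_1\oplus\cdots\oplus A_r$ permuted by $H$, with $r$ maximal. The number of non-zero components of a vector is $H$-invariant, so $r<M$. The stabilizer of $A_i$ is primitive on $A_i$ and has at most $M$ orbits on $A_i\times A_i$. We may therefore assume that $H$ is primitive and $|A|$ is large. Since $|A|^2\le M|H|$, the order of $H$ is large too.

Let $N$ be normal in $H$. By Clifford's theorem, $N$ spans an algebra $M_m(K)$ for some finite field $K$, of order $q$, and $A=K^m\otimes_KK^e$. The group $H$ normalizes $K$. For $v\neq0$, the Galois orbit of $x\in K$ is an invariant of the $H$-orbit of $(v,xv)$, so $q$ is bounded. The pure tensors form an $H$-stable generating set, so $me\le M(m+e)$ by Lemma 3.1, and $\min(m,e)\le2M$. Hence there is a bounded $\kappa$ such that, for every normal subgroup $N$,
$$|N|>\kappa\quad\Longrightarrow\quad e\le2M\ \text{ and }\ |C_H(N)|\le\kappa. \tag{3.1}$$

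Call a normal subgroup small if its order is at most $\kappa$. The centralizer of a product of two small subgroups has bounded index, and hence large order. By (3.1) the product is small. So there is a greatest small subgroup $R$, and $C_H(R)$ is not small. Let $N\subset C_H(R)$ be minimal among normal subgroups of $H$ which are not small. By (3.1) the center $Z$ of $N$ is small, so $Z=N\cap R$, and $N/Z$ is a minimal normal subgroup of $H/Z$. For this $N$, the number $e$ is bounded, $m$ is large, and
$$q^{2m}\le M|H|\le M\kappa\,|\operatorname{Aut}N|. \tag{3.2}$$
Since $|\operatorname{Aut}N|\le|N|^{\log_2|N|}$, we cannot have $\log|N|=O(\log^2m)$.

If $N/Z$ were abelian, coset representatives for $Z$ would be eigenvectors with distinct characters for the conjugation action of $N$ on $M_m(K)$. This would give $|N|\le\kappa m^2$, which is impossible. So $N/Z$ is a product of $u$ simple groups, permuted transitively by $H$. By minimality $N$ is perfect, and hence is a central product of $u$ quasisimple groups. Their $K$-spans are commuting matrix algebras $M_b(K)$, with $m=b^u$. The pure tensors in $A=(K^b)^{\otimes u}\otimes K^e$ form an $H$-stable set, so $b^ue\le M(ub+e)$. As $m$ is large, $u=1$. Thus $N$ is quasisimple and acts faithfully and absolutely irreducibly on $B=K^m$.

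By (F3), $N$ is not of Lie type in a characteristic other than $p$. If $N$ covers $A_n$, then $[H:N]\le2\kappa$, and (3.2) gives $m=O(n\log n)$. By (F4), $m\ge n-2$ and the image of $e_1-e_2$ has an $H$-orbit of size $O(n^2)$. This contradicts Lemma 3.1.

So $N$ is of Lie type over some $\mathbb F_{p^f}$. Let $n$ be the least dimension of a non-trivial module for the algebraic group, and let $s$ be the number of non-trivial factors in (F5). Since $B$ is defined over $K$, the set of indices of these factors is stable under translation by $[K:\mathbb F_p]$ modulo $f$. Hence $p^f\le q^s$. The order formulas give $|\operatorname{Aut}N|\le p^{2fn^2}$, so (3.2) yields
$$n^s\le m\le sn^2+O(1).$$
As $m$ is large, $n$ is large and $s\le2$. Therefore $N$ is of classical type over a bounded field, and $[H:N]\le\kappa|\operatorname{Out}N|$ is bounded.

By (F6), the highest weight of $B$ is supported on the first two nodes of the diagram, together with the last two in type $A$. The line in $B$ fixed by a Sylow $p$-subgroup is thus stable under a parabolic subgroup of index $2^{O(n)}$. A non-zero vector on it has an $H$-orbit of size $2^{O(n)}$, and Lemma 3.1 gives $m=O(n)$. So $s=1$, and by (F6) the module $B$ is a Frobenius twist of the natural module or its dual. Over $\mathbb F_p$ the twist is immaterial, and $A\cong B^e$. ∎

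**Proposition 3.3:** *If $G$ is transitive on a finite set $X$ and has boundedly many orbits on $X^4$, then $\mathbb C[X]$ is tame.*

*Proof:* Assume first that the action is faithful and primitive. If it is affine, then $G=A\rtimes H$ with $H$ irreducible on $A$. The $G$-orbits on $X^{k+1}$ correspond to the $H$-orbits on $A^k$. So $\mathbb C[X]\sim(H,\mathbb C[A])$, and Proposition 3.2 applies.

Otherwise the socle $N=S_1\times\cdots\times S_r$ is a transitive product of isomorphic simple groups, with trivial centralizer. By the O'Nan–Scott theorem [17], a point stabilizer $N_x$ has one of two forms. Either it is a product of proper subgroups of the $S_i$, or it is a product of full diagonal subgroups over the parts of a partition of $\{1,\dots,r\}$ into sets of a common size $s\ge2$.

Let $d(x,y)$ be the least number of non-trivial coordinates of an element of $N$ carrying $x$ to $y$. This function is $G$-invariant and takes every value from $0$ to its maximum, so the maximum is less than $M$. For the first form of $N_x$, the maximum is $r$. For the second, take an element which in each part has $\lfloor s/2\rfloor$ coordinates equal to some $a\ne1$ and the others equal to $1$. Every element of its $N_x$-coset has at least $\lfloor s/2\rfloor$ non-trivial coordinates in each part, so the maximum is at least $r/3$. Thus $r<3M$. Since $M_4(\mathbb C[X])$ is the number of orbits on $X^4$, Proposition 2.4 applies.

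In general, write $X=G/H$ and choose $G=G_0\supset\cdots\supset G_l=H$ with each group maximal in the preceding one. Each $G_i$ is a union of double cosets of $H$, so $l<M$. The set $G_i/H$ is a block of $X$, so $G_i$ has at most $M$ orbits on its fourth power, and hence on $(G_i/G_{i+1})^4$. By Corollary 1.2, $\mathbb C[X]$ is $\sim$ the set of the $\mathbb C[G_i/G_{i+1}]$. ∎

## 4. Bounded eighth moment

**Lemma 4.1:** *Let $\Gamma\subset PU(W)$ be finite, with an abelian normal subgroup $A$ which is irreducible on $W$. Then $C_\Gamma(A)=A$, the number of $\Gamma$-orbits on $A^k$ is at most $M_{2k+2}(W)$, and $W\sim(\Gamma,\mathbb C[A])$, where $\Gamma$ acts on $A$ by conjugation.*

*Proof:* Choose unitary lifts $u_a$ of the elements of $A$. By Schur's lemma the commutator pairing on $A$ is non-degenerate. So the $u_a$ are eigenvectors for conjugation by $A$, each character of $A$ occurring once, and they form a basis of $\operatorname{End}W$. A lift of an element of $C_\Gamma(A)$ is also an eigenvector, which proves the first claim.

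The tensors
$$u_{a_1}\otimes\cdots\otimes u_{a_k}\otimes(u_{a_1}\cdots u_{a_k})^{-1}$$
are linearly independent and do not depend on the lifts. They are therefore permuted by $\Gamma$, which proves the second claim and gives $\mathbb C[A]\preceq W$. Since $\Gamma$ permutes the lines $\mathbb Cu_a$, we have $|\chi_W(g)|^2\le|A^g|$, so $W\preceq\mathbb C[A]$. ∎

A projective representation $W$, with image $\Gamma\subset PU(W)$, will be called **basic** if one of the following holds.

* **(A)** $\Gamma$ has a normal subgroup $N$ of bounded index which is a product of boundedly many simple groups, and $W|_N$ lifts to an external tensor product of irreducible elementary representations.
* **(B)** $\Gamma$ is finite and has an elementary abelian normal subgroup $A$, irreducible on $W$, on which its action is standard.

Basic representations are tame, by Corollary 1.2 and Lemma 4.1. Recall that $V$ is **primitive** if it has no decomposition into two or more non-zero subspaces permuted by the group.

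**Proposition 4.2:** *Let $V$ be primitive with $M_6$ bounded. In any factorization of $V$ into tensor-indecomposable projective representations of dimension greater than $1$, the factors are basic and their number is bounded. If $G^\circ$ is irreducible on $V$, a bound on $M_4$ already implies that $V$ is basic.*

*Proof:* By Lemma 1.1(a) there are at most $\log_2M$ factors. Each factor $W$ is primitive and has $M_6(W)\le M$. Let $\Gamma\subset PU(W)$ be the image of $G$, and let $N\ne1$ be a closed normal subgroup of $\Gamma$. By primitivity, $W$ is isotypic under the preimage of $N$ in $U(W)$. So $W$ is the tensor product of an irreducible representation of this preimage and a multiplicity space, and $\Gamma$ acts projectively on both. As $W$ is tensor-indecomposable, $N$ is irreducible.

Take $N=\Gamma^\circ$ if $\Gamma$ is infinite, and a minimal normal subgroup otherwise. If $N$ is finite abelian, Lemma 4.1 and Proposition 3.2 give (B).

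In the other cases $N$ is a product $S_1\times\cdots\times S_r$ of simple groups. For connected $N$, this is because the center of its preimage consists of scalars. An element of $C_\Gamma(N)$ defines, by commutators, a character of the perfect group $N$, so $C_\Gamma(N)=1$ by Schur's lemma. For $0\le j\le r$, consider the sum of the irreducible $N$-submodules of $\operatorname{End}W$ on which exactly $j$ of the $S_i$ act non-trivially. It is non-zero and $\Gamma$-stable. Hence $r<M_4(W)$, and Proposition 2.4 gives (A).

This last paragraph uses only the irreducibility of $N$ and a bound on $M_4$, which proves the final assertion. ∎

We come to the main result. Applied to the family of all pairs with $M_8\le M$, it gives (0.1).

**Theorem 4.3:** *For a family of pairs $(G,V)$, the following are equivalent.*

*(a) $M_8(G,V)$ is bounded.*

*(b) $V$ is a sum of boundedly many representations $\operatorname{Ind}_H^GW$, where $H$ is open, $G$ has boundedly many orbits on $(G/H)^4$, and $W$ is projectively a tensor product of boundedly many basic representations of $H$.*

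*(c) $V$ is tame.*

*(d) There is a constant $C$ such that $M_{2k}(G,V)\le C^{k^2}$ for all $k$ and all pairs in the family.*

*Proof:* Assume (a). Then $V$ has at most $M$ irreducible summands, each with $M_8\le M$. Write such a summand as $\operatorname{Ind}_H^GW$ with $\dim W$ minimal, so that $W$ is primitive. By Lemma 1.1(b), $M_8(H,W)\le M$ and $G$ has at most $M$ orbits on $(G/H)^4$. Proposition 4.2 now gives (b).

Assume (b). The basic representations are tame, and so is $\mathbb C[G/H]$ by Proposition 3.3. Corollary 1.2 gives (c).

If (c) holds, Lemma 1.3 gives $\|V\|_t\le c^t$, which is (d). Finally, (d) contains (a). ∎

**Corollary 4.4:** *In (0.1), $M_8$ may be replaced by $M_6$ if $V$ is primitive, and by $M_4$ if $G$ is connected or $G^\circ$ is irreducible on $V$.*

*Proof:* Apply Proposition 4.2 to the irreducible summands of $V$, and then Lemma 1.3. ∎

**Corollary 4.5:** *Let $V$ be a finite-dimensional complex representation of an arbitrary group. The composition length of $V^{\otimes k}$ is at most $C^{k^2}$, where $C$ depends only on the length of $V^{\otimes4}$.*

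*Proof:* Replace $V$ by its semisimplification, the group by its Zariski closure, and this reductive group by a maximal compact subgroup. None of these steps changes the length $\ell_k$ of $V^{\otimes k}$, and now $\ell_k\le M_{2k}\le\ell_k^2$. ∎

Applying this to $V\oplus V^*$ gives a criterion for interpolation by ultraproducts [2], [7]. A sequence of complex representations generates a tensor category with objects of finite length if and only if its fourth tensor powers have bounded length along the ultrafilter. In such a category the length of the $k$th tensor power of any object is $e^{O(k^2)}$.

None of the exponents can be lowered.

* Let $G=U(1)^{q+1}\rtimes PGL_2(q)$ act monomially on $\mathbb C^{q+1}$. Here $F(a,b)=0$ for $a\ne b$, and triple transitivity gives $M_2=1$, $M_4=3$, $M_6=16$. The cross ratio gives $M_8\ge q-2$. So the moments of total degree at most $7$ do not bound the eighth.
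* For an odd prime $q$, take the $q$-dimensional representation of the Heisenberg group extended by $SL_2(q)$. Here $\operatorname{End}V$ is the sum of the scalars and one irreducible module, so $M_4=2$ and $V$ is primitive. Lemma 4.1 gives $M_6\ge q$.
* The irreducible representations of $SU(2)$ have $M_2=1$ and $M_4=\dim V$.
* For $GL_n(2)$ on $\mathbb C[\mathbb F_2^n]$ with $n\ge2k$, the moment $M_{2k}$ is the number of subspaces of $\mathbb F_2^{2k}$. It is independent of $n$ and at least $2^{k^2}$.

## 5. Limits of Sato–Tate functions

As in [14], we give $\mathbb N^{\mathbb N\times\mathbb N}$ the product topology. Since $F_{G,V}(a,b)^2\le M_{2a+2b}(G,V)$, Theorem 4.3 says that *a set of Sato–Tate functions is relatively compact if and only if $F(4,4)$ is bounded on it.* The limit points fall into three classes.

**Theorem 5.1:** *If $F$ is a limit of Sato–Tate functions, exactly one of the following holds.*

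*(i) $F$ is a Sato–Tate function, and so $\log F(k,k)=O(k)$.*

*(ii) $\log F(k,k)\asymp k\log k$ as $k\to\infty$.*

*(iii) $\log F(k,k)\asymp k^2$ as $k\to\infty$.*

*Proof:* Let $F_{G_\nu,V_\nu}\to F$. Suppose $\dim V_\nu=n$ for infinitely many $\nu$. Along a subsequence, the Haar measures of the images in $U(n)$ converge weakly to an idempotent probability measure. This is the Haar measure of a closed subgroup [11], which gives (i).

Otherwise $\dim V_\nu\to\infty$, and comparison with $U(V_\nu)$ gives $F(k,k)\ge k!$. The eighth moments are bounded, so $V_\nu\sim\mathcal W_\nu$ for sets $\mathcal W_\nu$ of elementary pairs. If the members of type IV have $\dim U$ bounded, they are also of type I, and Lemma 1.3 gives (ii). If not, pass to a subsequence with $W_\nu\in\mathcal W_\nu$ of type IV and $\dim U_\nu\to\infty$. For each fixed large $t$ and all large $\nu$,
$$2^{\varepsilon t}\le\|W_\nu\|_t\le c\,\|V_\nu\|_{ct}^{\,c}.$$
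So $F(k,k)^{1/2k}$ grows at least exponentially, and Theorem 4.3(d) gives (iii). ∎

The sequences $(U(n),\mathbb C^n)$ and $(GL_n(2),\mathbb C[\mathbb F_2^n])$ show that (ii) and (iii) both occur.

## 6. Recognizing the identity component

Say that $(G,V)$ and $(G',V')$ **agree to order $d$** if
$$\int_G\prod_i|\chi(g^{a_i})|^2\,dg=\int_{G'}\prod_i|\chi'(g^{a_i})|^2\,dg$$
for all finite sequences of positive integers with $\sum a_i\le d$. Equivalently, every Schur functor of degree at most $d$ has invariants of the same dimension when applied to $\operatorname{End}V$ and to $\operatorname{End}V'$. For monodromy groups, these integrals are obtained from traces of powers of Frobenius.

In [14], imprimitivity is detected through an atom of the Sato–Tate measure at $0$. Limit measures need not be determined by their moments, so we look instead for the simultaneous vanishing of many values $\chi(g^m)$.

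**Lemma 6.1:** *Let $(G_\nu,V_\nu)$ be a sequence of pairs with $V_\nu$ irreducible, but reducible under $G_\nu^\circ$. Suppose $\limsup_\nu\|V_\nu\|_t\le t^c$ for all even $t$. Then there are $\delta>0$ and $b$ such that, for every $\nu$ and every finite set $P$ of primes greater than $b$,*
$$\Pr\bigl[\chi_\nu(g^m)=0\text{ for all }m\in P\bigr]\ge\delta-b\sum_{m\in P}\frac1m.$$

*Proof:* We drop the index $\nu$. The eighth moments are bounded. By the lower bound in Lemma 1.3, pairs $(S,W)$ of type IV with $W\preceq V$ have $|S|$ bounded.

If $V$ is imprimitive, it is induced from a maximal open subgroup $H$. Let $\Gamma$ be the primitive group induced on $G/H$, and $\theta$ its permutation character. If $V$ is primitive, the multiplicity space for $G^\circ$ is a tensor factor of dimension greater than $1$ with finite projective image. Let $W$ be an indecomposable tensor factor of that space, $\Gamma$ its image, and $\theta=|\chi_W|^2$. In both cases $\theta$ is a character of a finite quotient $\Gamma$ of $G$, and $\theta(g)=0$ implies $\chi(g)=0$.

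Suppose $|\Gamma|$ is bounded. The character $\theta$ has a zero, by Jordan's theorem on transitive groups or Burnside's on irreducible characters. For a prime $m>|\Gamma|$, the value $\theta(g^m)$ is a Galois conjugate of $\theta(g)$. The probability in question is therefore at least $1/|\Gamma|$.

Now let $|\Gamma|$ be large. The proofs of Propositions 3.3 and 4.2 describe $\Gamma$, and the elementary pairs arising there are all $\preceq V$. In the affine case and in case (B), $|A|$ would thus be bounded, and so would $|\Gamma|$. Hence Proposition 2.4 applies, with $N$ a product of isomorphic simple groups of large order. Type IV is excluded. So are non-trivial representations of type I, by Jordan's theorem on finite linear groups. Therefore $N=A_n^r$, with $r$ and $[\Gamma:N]$ bounded, and only type III occurs. By the Frobenius character formula, $\theta|_N$ is integer-valued and depends only on the numbers of cycles of length at most $j$ in the $r$ coordinates, for a bounded $j$.

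For a uniform element of $N$ we have $\theta\ge0$, $\mathbb E\theta=1$ and $\mathbb E\theta^2\ge2$, while $\mathbb E\theta^4$ is bounded. By Hölder's inequality,
$$1\le\mathbb E(\theta-1)^2\le\bigl(\mathbb E|\theta-1|\bigr)^{2/3}\bigl(\mathbb E(\theta-1)^4\bigr)^{1/3}.$$
Since $\mathbb E|\theta-1|=2\Pr[\theta=0]$, this probability is bounded below. For $m$ prime, $\theta(g^m)=\theta(g)$ unless some coordinate of $g$ has a cycle of length $im$ with $i\le j$. A random element of $A_n$ has a cycle of length $\ell$ with probability at most $2/\ell$, so the exception has probability at most $2rj/m$. Dividing by $[\Gamma:N]$ proves the lemma. ∎

**Lemma 6.2:** *Let $V_\nu$ be irreducible representations of connected groups with $M_4$ bounded, and put $Y_m=|\chi_\nu(g^m)|^2$. Then $\|V_\nu\|_t\le t^c$. Along a subsequence, the expectation of each monomial in the $Y_m$ has a limit, denoted by $\mathbf E$, and there is a $b$ such that for $m\ge b$ and $m'\ge bm$,*
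$$\mathbf EY_m>0,\qquad\mathbf EY_m^2\le b\,(\mathbf EY_m)^2,\qquad\mathbf E(Y_mY_{m'})=\mathbf EY_m\cdot\mathbf EY_{m'}.$$

*Proof:* By Proposition 4.2, $V_\nu$ is projectively an external tensor product of boundedly many representations of types I and II. The first claim follows from Lemma 1.3. Along a subsequence, the number of factors is constant, and each factor is either fixed or given by fixed partitions for groups of increasing rank in one classical series. The factors are independent, so it suffices to treat one of them.

For a fixed connected group with maximal torus $T$, let $f,h\in\{1,|\chi|^2,|\chi|^4\}$. The Weyl integration formula gives
$$\int f(g^m)h(g^{m'})\,dg=\int_Tf(x^m)h(x^{m'})w(x)\,dx,$$
where $w$ is a trigonometric polynomial with constant term $1$. If $m$ and $m'/m$ are large, only the constant terms contribute, and the integral is $\int_Tf\cdot\int_Th$. This gives all three assertions.

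For a factor of increasing rank, the character is a fixed non-zero polynomial of degree at most $M$ in the traces $\operatorname{tr}(g^i)$, $1\le i\le M$, and in the unitary case their conjugates [13]. By [3], the joint moments of these traces, for all $i\ge1$, converge to those of independent non-degenerate Gaussian variables. (Here $SU(n)$ may be replaced by $U(n)$ because $Y_m$ is insensitive to scalars, and $SO(n)$ by $O(n)$ because their invariants agree in degree less than $n$.) Thus $\mathbf EY_m>0$. The $L^2$ and $L^4$ norms are equivalent on the finite-dimensional space of polynomials of degree at most $M$ in $2M$ standard real Gaussians, which gives the second assertion. If $m'>Mm$, then $Y_m$ and $Y_{m'}$ involve disjoint sets of traces, which gives the third. ∎

**Theorem 6.3:** *For every $M$ there is a $d$ with the following property. Let $V$ be an irreducible representation of a connected compact Lie group $G$, with $M_4(G,V)\le M$. If $(G',V')$ agrees with $(G,V)$ to order $d$, then $V'$ is irreducible under $G'^\circ$. Its restriction to $G'^\circ$ is then projectively an external tensor product of boundedly many representations of types I and II.*

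*Proof:* The second statement follows from the first and Proposition 4.2. If the first fails, there are counterexamples $(G_\nu,V_\nu)$, $(G'_\nu,V'_\nu)$ which agree to order $\nu$, for each $\nu\ge4$. Pass to a subsequence as in Lemma 6.2. As $M_2(V'_\nu)=1$ and $\|V'_\nu\|_t=\|V_\nu\|_t$ for $t\le2\nu$, Lemma 6.1 applies to the $V'_\nu$. Take $b\ge2$ large enough for both lemmas.

Fix an integer $L>2b/\delta$. Choose primes $b<m_1<\cdots<m_L$ with $m_{i+1}\ge bm_i$ and $b\sum1/m_i\le\delta/2$. Define
$$Z=\frac1L\sum_{i=1}^L\frac{Y_{m_i}}{\mathbf EY_{m_i}}$$
on $G_\nu$, and define $Z'$ on $G'_\nu$ by the same formula, with the same denominators. By Lemma 6.2, $\mathbf E(Z-1)^2\le b/L<\delta/2$. For large $\nu$, the functions $(Z-1)^2$ and $(Z'-1)^2$ have the same expectation. But $Z'$ vanishes with probability at least $\delta/2$ by Lemma 6.1, so that expectation is at least $\delta/2$. This is a contradiction. ∎

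One cannot conclude in Theorem 6.3 that the two projective images are isomorphic, even when $\dim V=\dim V'$. The representations $\operatorname{Sym}^2\mathbb C^n$ of $U(n)$ and $\Lambda^2\mathbb C^{n+1}$ of $U(n+1)$ have equal dimension. Their characters are interchanged by changing the sign of every $\operatorname{tr}(g^i)$, so by [3] they agree to any given order once $n$ is large.

Three questions remain open here. We do not know whether the moments of $\chi(g)$ alone, without those of $\chi(g^m)$, suffice in Theorem 6.3. We do not know whether the set of limits in Theorem 5.1 is countable. Nor do we know whether the constant $C$ in (0.1) can be taken polynomial in $M$.
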